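\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Sa}{{\mathbb S}^1}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\spinc}{$\mathrm{Spin}^{\mathbb C}$}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Beyond the basic classes]
{An obstruction to symplectic structures not seen by the Seiberg-Witten basic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed $4$-manifolds with fundamental group $\Z$ which are
homeomorphic to a symplectic manifold, have its Seiberg-Witten
invariants in every finite cover, and admit no symplectic structure.
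With fundamental group $\Z^2$ the model can be taken K\"ahler, and then
no finite cover is symplectic. The obstruction is an adjunction
inequality on a glued manifold for classes which lie outside the convex
hull of its basic classes.
\end{abstract}

\maketitle

\section{Statement of results}
\label{sec:intro}

Taubes proved that the canonical class of a closed symplectic
$4$-manifold with $b^+>1$ is an extremal basic class, with
Seiberg-Witten invariant $\pm1$ \cite{T1,T2}. This gives the standard
way of showing that a manifold with the homotopy type of a symplectic
one is not symplectic. One computes the invariants of the manifold or of
a finite cover, usually by gluing formulae such as those of
\cite{Mu,MST,T4}, and finds that they do not fit \cite{KMT,Sz,FS}. For
products $\Sa\times Y$ this test is complete, by the theorem of Friedl
and Vidussi \cite{FV}. It is natural to ask whether it is complete in
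general, that is, whether the basic classes of a manifold and of its
finite covers decide if it is symplectic. Our first result is that they
do not, even for infinite cyclic fundamental group.

\begin{thm}
\label{thm:1}
There are a closed symplectic $4$-manifold $X$ with $\pi_1(X)=\Z$, and
infinitely many pairwise non-diffeomorphic smooth $4$-manifolds $X_j$
with homeomorphisms $h_j:X_j\to X$, such that:
\begin{enumerate}
\item for every finite cover of $X$, including $X$ itself, the lift of
$h_j$ identifies its Seiberg-Witten invariants with those of the
corresponding cover of $X_j$;
\item no $X_j$ admits a symplectic structure.
\end{enumerate}
\end{thm}

\begin{thm}
\label{thm:2}
There is a K\"ahler surface $X$ with $\pi_1(X)=\Z^2$ for which the same
holds, and for which no finite cover of any $X_j$ admits a symplectic
structure.
\end{thm}

In both cases $X$ is the sum of a $K3$ surface and a $T^3$-bundle over
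the circle along a torus $T$. It contains a second torus $F$, disjoint
from $T$. Given a knot $K$, let $X_K$ be the result of Fintushel-Stern
knot surgery along $F$ (the definitions are in
section~\ref{sec:split}). Then
\begin{equation}
\label{eqn:SW}
SW_{X_K}=\pm\,(e^{T}-e^{-T})^2\,\Delta_K(e^{2F}),
\end{equation}
where $\Delta_K$ is the symmetrised Alexander polynomial. So the basic
classes lie in the rectangle with vertices $\pm2T\pm2(\deg\Delta_K)F$.
Here $\deg\Delta_K$ is the top exponent, which is at most the Seifert
genus $g(K)$. Embedded surfaces behave as if this rectangle were larger.

\begin{thm}
\label{thm:3}
For every knot $K$ and every closed connected oriented surface
$\Sigma\subset X_K$ of genus $g(\Sigma)\geq1$,
$$
2g(\Sigma)-2\ \geq\ \Sigma\cdot\Sigma+2\,|T\cdot\Sigma|+2g(K)\,|F\cdot\Sigma| .
$$
\end{thm}

Combining this with Donaldson's construction of symplectic surfaces we
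will obtain

\begin{cor}
\label{cor:4}
If $X_K$ admits a symplectic structure, then $\Delta_K$ is monic and
$\deg\Delta_K=g(K)$.
\end{cor}

To prove theorem~\ref{thm:3} we look at a long piece of an infinite
cyclic cover of $X_K$. Such a piece is symplectic whether or not $X_K$
is, and it can be closed up by two caps which do not depend on its
length. We apply the adjunction inequality in the closed manifold and
let the length go to infinity.

The closest earlier work is that of Kronheimer \cite{Kr1,Kr2}, who used
cyclic covers and taut foliations to bound the genus in $\Sa\times Y$,
and deduced that some of these products are not symplectic. Our argument
adapts his idea. In his examples, as in the knot surgeries of Ni
\cite{Ni}, the knot group survives, and the obstruction is visible in
the Seiberg-Witten invariants of finite covers \cite{FV,Ni}. In ours the
knot group is killed. The capping of a taut foliation is taken from
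Eliashberg \cite{El} and Kronheimer and Mrowka \cite{KM2}. Levine,
Lidman and Piccirillo \cite{LLP} have already shown, using Heegaard
Floer homology of hypersurfaces, that surgery on knots with $\Delta_K=1$
can give infinitely many smooth structures when $b_1>0$. What we add is
the genus bound and the obstruction to symplectic structures.

The method needs $b_1>0$ and says nothing about simply connected
manifolds. Also, $X_K$ is symplectic when $K$ is fibred \cite{FS}, but
we do not decide the case of non-fibred knots which satisfy the
conclusion of corollary~\ref{cor:4}.

\section{Seiberg-Witten invariants}
\label{sec:sw}

We collect the results on which we rely. Manifolds are smooth and
oriented unless otherwise stated, and we identify $H_2$ with $H^2$ on a
closed $4$-manifold. For $Z$ closed and connected with $b^+>1$ we write
$$
SW_Z=\sum_{\mathfrak s}SW_Z(\mathfrak s)\,e^{c_1(\mathfrak s)}\in\Z[H^2(Z;\Z)],
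$$
the sum being over the \spinc{} structures whose moduli space has
expected dimension zero. It is defined up to an overall sign. The basic
classes are the exponents which occur. In the manifolds to which we
apply this, $H^2$ has no torsion, so $c_1(\mathfrak s)$ determines
$\mathfrak s$.

\begin{thm}[Taubes \cite{T1,T2,T3}]
\label{thm:taubes}
Let $(Z,\omega)$ be closed and symplectic with $b^+>1$, and let
$K_\omega$ be its canonical class. Then $K_\omega$ is a basic class with
invariant $\pm1$. Every basic class $c$ satisfies
$|c\cdot[\omega]|\leq K_\omega\cdot[\omega]$, with equality only for
$c=\pm K_\omega$. Moreover $Z$ is of simple type.
\end{thm}

\begin{defn}
For a closed $4$-manifold $Z$, let $\A(Z)$ be the set of
$\kappa\in H^2(Z;\R)$ such that
\begin{equation}
\label{eqn:adj}
2g(\Sigma)-2\geq\Sigma\cdot\Sigma+|\kappa\cdot\Sigma|
\end{equation}
for every closed connected oriented surface $\Sigma\subset Z$ of genus
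at least one.
\end{defn}

This set is convex, symmetric about the origin and preserved by
orientation preserving diffeomorphisms. It is bounded, as one sees by
applying \eqref{eqn:adj} to surfaces representing a basis of
$H_2(Z;\R)$. Theorem~\ref{thm:3} says that
$\pm2T\pm2g(K)F\in\A(X_K)$ for all choices of signs.

\begin{thm}[\cite{KM1,MST,OS1}]
\label{thm:adj}
Let $(Z,\omega)$ be closed and symplectic with $b^+>1$. Then
\eqref{eqn:adj} holds for $\kappa=K_\omega$ whenever
$\Sigma\cdot\Sigma\geq0$. If $b_1(Z)=0$ it holds without this
restriction, so that $K_\omega\in\A(Z)$.
\end{thm}

The next lemma extends Taubes' inequality from the basic classes to
$\A(Z)$. The argument is that of \cite{Kr2}.

\begin{lem}
\label{lem:don}
If $\omega$ is a symplectic form on $Z$ inducing the orientation and
$\kappa\in\A(Z)$, then
$|\kappa\cdot[\omega]|\leq K_\omega\cdot[\omega]$.
\end{lem}

\begin{proof}
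Nearby symplectic forms have the same canonical class, so by continuity
we may suppose $[\omega]$ rational. By Donaldson \cite{Do}, arbitrarily
large multiples of $[\omega]$ are represented by connected symplectic
surfaces $\Sigma$. These satisfy
$2g(\Sigma)-2=\Sigma\cdot\Sigma+K_\omega\cdot\Sigma$, so they have
positive genus when the multiple is large. Now compare with
\eqref{eqn:adj}.
\end{proof}

Let $F\subset Z$ be a torus with trivial normal bundle, and let $M_K$ be
the exterior of a knot $K$. Knot surgery replaces a neighbourhood
$\Sa\times(\Sa\times D^2)$ of $F$ by $\Sa\times M_K$, the longitude of
$K$ going to $\partial D^2$. Call the result $Z_K$. There is a map
$M_K\to\Sa\times D^2$ which is the identity on the boundary, and it
gives a degree one map $q:Z_K\to Z$ which is an isomorphism on
cohomology. We use $q^*$ to identify the cohomology groups. The
following are cases of Taubes' product formula along essential $3$-tori
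\cite{T4}, together with \cite{MT}; see also \cite{FS}.

\begin{prop}
\label{prop:product}
Suppose that $b^+(Z)>1$ and that the class of $F$ is not torsion.
\begin{enumerate}
\item $SW_{Z_K}=\pm SW_Z\cdot\Delta_K(e^{2F})$.
\item If $SW_Z=\pm1$ and $H^1(Z;\Z)\to H^1(F;\Z)$ is onto, then the sum
of $Z$ with the elliptic surface $E(n)$, along $F$ and a fibre, has
invariant $\pm(e^F-e^{-F})^n$.
\end{enumerate}
\end{prop}

\section{The glued manifolds}
\label{sec:split}

Let $B=\R^2/\Z^2$, with coordinates $(x,y)$. Fix concentric closed discs
$D_1\subset D_2\subset D_3$ of increasing radii inside the square
$|x|,|y|<\frac14$. For a knot $K$ put
$$
Y_K=M_K\cup\big((B-\operatorname{int}D_1)\times\Sa\big).
$$
The meridian of $K$ is glued to the factor $\Sa=\R/\Z$, whose coordinate
is $z$, and the longitude is glued to $\partial D_1$. We orient $Y_K$ by
$dz\wedge dx\wedge dy$. For the unknot $Y_K=T^3$. We regard $M_K$ as
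lying over $D_1$, and speak accordingly of the parts of $Y_K$ over and
outside $D_3$.

Fix $\epsilon\in\{0,1\}$, and a smooth map $\psi:\R/\Z\to\R/\Z$ of
degree one which vanishes on $[-\frac14,\frac14]$. The formula
$$
f(x,y,z)=(x,\,y+\epsilon\psi(x),\,z)
$$
defines a diffeomorphism $f$ of $Y_K$ which is the identity over $D_3$.
Let $N_K$ be its mapping torus, with coordinate $t\in\R/\Z$ on the base,
oriented by $dt\wedge dz\wedge dx\wedge dy$. It contains the disjoint
tori
$$
T=\{y=\tfrac12,\ t=\tfrac12\},\qquad F=\{(x,y)=p_0\},
$$
where $p_0$ is a point of $\operatorname{int}D_3-D_1$. We orient them by
$dz\wedge dx$ and $dt\wedge dz$ respectively.

\begin{defn}
$X_K$ is the sum of $N_K$ and an elliptic $K3$ surface along $T$ and a
smooth fibre, with a gluing map fixed independently of $K$. For the
unknot we write $N$ and $X$. We keep the letter $T$ for a parallel copy
of this torus in $X_K$.
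\end{defn}

Since $f$ is the identity over $D_3$, the manifold $X_K$ is obtained
from $X$ by knot surgery on a parallel copy of $F$. For $a\neq0$ the
form
\begin{equation}
\label{eqn:omega}
dx\wedge dy+a\,dz\wedge dx+dt\wedge dz
\end{equation}
is symplectic on $N$, and $T$ is a symplectic torus for it. Rescale a
K\"ahler form on the $K3$ surface, by a negative constant if $a<0$, so
that the areas of the two tori agree. Gompf's construction \cite{Go}
then gives a symplectic form $\omega_a$ on $X$. The underlying smooth
manifold does not depend on $a$.

When $\epsilon=0$ we have $N=T^4$. Then $X$ is a Lefschetz fibration in
tori over a torus, with $24$ singular fibres, and so it is diffeomorphic
to a projective elliptic surface \cite{Ma}.

\begin{lem}
\label{lem:pi1}
The group $\pi_1(X_K)$ is $\Z^2$ if $\epsilon=0$ and $\Z$ if
$\epsilon=1$. The image of $\pi_1(M_K)$ in it is trivial, and
$q:X_K\to X$ is an isomorphism on fundamental groups.
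\end{lem}

\begin{proof}
The complement of a fibre in the $K3$ surface is simply connected. Hence
$\pi_1(X_K)$ is the quotient of $\pi_1(N_K)$ by the normal closure of
the $x$ and $z$ loops. The $z$ loop is a meridian of $K$, so
$\pi_1(M_K)$ dies. There remain the commuting loops $y$ and $t$, and the
relation $y^\epsilon=1$, which comes from $f_*(x)=xy^\epsilon$.
\end{proof}

\begin{lem}
\label{lem:basic}
Formula \eqref{eqn:SW} holds, the classes $T$ and $F$ are linearly
independent, and $K_{\omega_a}=2\operatorname{sign}(a)\,T$. If
$\Delta_K=1$, the lift of $q$ identifies the Seiberg-Witten invariants
of corresponding finite covers of $X_K$ and $X$.
\end{lem}

\begin{proof}
We have $b^+(N)=3-\epsilon$. The plane field $\ker dz\cap\ker dt$ is
symplectic for \eqref{eqn:omega} and has the nowhere zero section
$\partial_y$, and the quotient by it is framed by $dt,dz$. So the
canonical class of $N$ vanishes, and $SW_N=\pm1$ by
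theorem~\ref{thm:taubes}. The closed forms $dx,dz$ on $N$ restrict to a
basis of $H^1(T;\Z)$. Both $T$ and $F$ are symplectic in $X$, so they
are not torsion. They are independent because the torus $\{z=t=0\}$
meets $F$ once and misses $T$. Proposition~\ref{prop:product} now gives
\eqref{eqn:SW}. The basic classes of $X$ are $0$ and $\pm2T$, so
theorem~\ref{thm:taubes} identifies $K_{\omega_a}$.

By lemma~\ref{lem:pi1}, a finite cover of $X_K$ is obtained from the
corresponding cover of $X$ by knot surgery with $K$ on each component of
the preimage of the surgery torus. Each component projects to a non-zero
multiple of $F$, so it is not torsion. The last statement follows from
proposition~\ref{prop:product}.
\end{proof}

\begin{lem}
\label{lem:homeo}
If $\Delta_K=1$, then $q$ is homotopic to a homeomorphism.
\end{lem}

\begin{proof}
By Freedman's theorem \cite[11.7B]{FQ} there is a locally flat
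concordance from $K$ to the unknot whose exterior $E$ has $\pi_1(E)=\Z$.
It is a homology cobordism, relative to the boundary, from $M_K$ to
$\Sa\times D^2$. Let $X^\circ$ be the part of $X$ left untouched by the
knot surgery. Then
$$
H=(X^\circ\times[0,1])\cup(\Sa\times E)
$$
is a topological cobordism from $X_K$ to $X$. The proof of
lemma~\ref{lem:pi1}, with $E$ in place of $M_K$, shows that both ends
have the fundamental group $\pi$ of $H$, and that $\pi_1(E)$ maps
trivially to $\pi$. By excision the homology of $H$ relative to either
end, with coefficients in $\Z[\pi]$, is zero. So $H$ is an
$h$-cobordism. The groups $\Z$ and $\Z^2$ are good and have trivial
Whitehead group, hence $H$ is a product \cite[7.1A]{FQ}.

The map $\partial E\to\Sa\times D^2$ given by $q$ and the identity
extends over $E$, because its class in $H^1(\partial E;\Z)$ does. This
gives a retraction $H\to X$ which restricts to $q$ on $X_K$. Therefore
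the homeomorphism coming from the product structure is homotopic to $q$.
\end{proof}

\section{Contact structures on $Y_K$}
\label{sec:contact}

The genus of $K$ enters through the following result. We write
$g=g(K)$.

\begin{prop}
\label{prop:forms}
For every sufficiently small $a\neq0$ there exist on $Y_K$ a closed
$2$-form $\Omega$, a $1$-form $\alpha$, a positive contact structure
$\xi_+$ and a negative contact structure $\xi_-$ with these properties.
\begin{enumerate}
\item $\alpha\wedge\Omega>0$. Outside $D_3$ we have $\alpha=dz$ and
$\Omega=dx\wedge dy+a\,dz\wedge dx$. In particular $\alpha$ and $\Omega$
are invariant under $f$.
\item $\Omega$ is nowhere zero on $\xi_+$ and on $\xi_-$.
\item Orient $\ker\alpha$ by $\Omega$. Its Euler class, relative to the
section $\partial_y$ given outside $D_3$, is Poincar\'e dual to $-2g$
times the $z$ circle.
\end{enumerate}
\end{prop}

\begin{proof}
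We first build a foliation of $Y_K$ which is transverse to the $z$
circles outside $M_K$. Let $S_0\subset M_K$ be a Seifert surface of
genus $g$. By Gabai \cite[Theorem 5.5]{Ga}, $M_K$ has a cooriented
foliation with $S_0$ as a leaf, in which every leaf meets a closed
transversal, and which meets $\partial M_K$ transversally in a foliation
without Reeb components. It can be taken smooth, since $S_0$ is not a
torus. (For the unknot take the foliation by discs.) The boundary
foliation has the closed leaf $\partial S_0$, so after an isotopy it is
transverse to the $z$ circles. Extend it as a product over the annulus
$D_3-D_1$.

Let $G$ be the group of increasing homeomorphisms of $\R$ which commute
with the integer translations. The holonomy around $\partial D_1$ is an
element $h\in G$, and $\partial S_0$ gives a fixed point of $h$. The
maps $h$ and $h^2$ have the same fixed points, and they move every other
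point in the same direction. Hence they are conjugate by some $k\in G$
which fixes those points, and
$$
h=khk^{-1}h^{-1}.
$$
So the holonomy extends to a representation $\rho$ of the fundamental
group of the punctured torus $B-D_1$ in $G$, with a global fixed point.

A foliation with holonomy $\rho$, transverse to the $z$ circles, is
given by an equivariant map $u$ from the universal cover of $B-D_1$ to
$G$. Its leaves are the graphs $z=u(p)(\theta)$, for $\theta\in\R$. The
set $G$ is convex, and $\rho$ acts on it affinely by precomposition. We
can therefore patch the given $u$ over the annulus with locally constant
choices elsewhere, using a smooth partition of unity. The result is a
foliation $\F$ of $Y_K$ with smooth leaves and continuous tangent
planes, which is smooth over $D_2$. The fixed point of $\rho$ extends
$S_0$ to a closed leaf $S$ of genus $g+1$.

Next we construct $\Omega$. Every point of $M_K$ lies on an embedded
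closed transversal over $\operatorname{int}D_2$. Such a curve has a
neighbourhood $D^2\times\Sa$ whose discs lie in leaves, and we pull back
to it a non-negative bump $2$-form from $D^2$. A finite sum of these is
a closed form $\Omega_0$, supported over $\operatorname{int}D_2$, which
is non-negative on $T\F$ and positive on $T\F|_{M_K}$. Let $\sigma$ be a
$2$-form on $B$ which vanishes on $D_1$, is positive elsewhere, and
equals $dx\wedge dy$ outside $D_3$. Let $b$ be a closed $1$-form on $B$
which vanishes on $D_1$ and equals $dx$ outside $D_3$. The form
$\Omega_0+\sigma$ is positive on $T\F$ everywhere, and for small $a$ so
is
$$
\Omega=\Omega_0+\sigma+a\,dz\wedge b .
$$
The condition $\alpha\wedge\Omega>0$ is convex in $\alpha$, and $dz$
satisfies it on a neighbourhood of the part outside $D_3$. A partition
of unity gives $\alpha$ as in (1).

A cooriented foliation with smooth leaves and continuous tangent planes,
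on a closed oriented $3$-manifold other than $\Sa\times S^2$, can be
$C^0$-approximated by positive and by negative contact structures. This
is the extension of the theorem of Eliashberg and Thurston \cite{ET}
proved by Bowden \cite{Bo} and, for taut foliations such as ours, by
Kazez and Roberts \cite{KR}. It gives (2).

For (3), note that $\ker\alpha$ and $T\F$ both project isomorphically to
$TY_K/\ker\Omega$. Outside $M_K$ let $v=\partial_y+w\,\partial_z$ be the
lift of $\partial_y$ to $T\F$. Outside $D_3$ we have
$$
\Omega(\partial_x,\partial_y+s\,w\,\partial_z)=1-asw>0,\qquad 0\leq s\leq1,
$$
when $a$ is small. So there $\partial_y$ and $v$ give homotopic
non-vanishing sections of $TY_K/\ker\Omega$. It remains to find the
Euler class of $T\F$ relative to $v$. It lies in
$H^2(M_K,\partial M_K)=\Z$, and its value on $S_0$ is $\chi(S)=-2g$.
\end{proof}

\section{Gluing the caps}
\label{sec:glue}

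Let $Z$ be a closed connected $4$-manifold and $Y\subset Z$ a closed
connected cooriented hypersurface which does not separate. Cutting along
$Y$ gives a cobordism $W$ from $Y$ to itself, and we orient $Y$ as the
outgoing end. Let $W_m$ be the composite of $m$ copies of $W$. It is a
piece of an infinite cyclic cover of $Z$.

If a symplectic form restricts to $\Omega'$ on a cooriented hypersurface
$Y$, then its canonical bundle along $Y$ is identified with the dual of
$TY/\ker\Omega'$. The identification is natural up to homotopy.

\begin{prop}
\label{prop:caps}
Let $L$ be a complex line bundle on $Z$. Let $\xi_+$ and $\xi_-$ be a
positive and a negative contact structure on $Y$, and let $\Omega_\pm$
be closed $2$-forms on $Y$, nowhere zero on $\xi_\pm$ respectively.
Suppose that the following hold for every $m\geq1$.
\begin{enumerate}
\item $b^+(W_m)>1$, and the first homology of the incoming end maps onto
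$H_1(W_m;\Z)$.
\item $W_m$ has a symplectic form $\omega_m$, inducing its orientation,
which restricts to $\Omega_-$ on the incoming end and to $\Omega_+$ on
the outgoing end.
\item The canonical bundle of $\omega_m$ is isomorphic to the pull-back
of $L$, by an isomorphism whose restrictions
$(TY/\ker\Omega_\pm)^*\to L|_Y$ to the two ends do not depend on $m$.
\end{enumerate}
Then $c_1(L)\in\A(Z)$.
\end{prop}

\begin{proof}
We use Eliashberg's theorem \cite[Theorem 1.3]{El}. If $\xi$ is a
positive contact structure on a closed $3$-manifold $V$, and $\Omega'$
is a closed $2$-form positive on $\xi$, then there is a compact
symplectic manifold $C$ with $\partial C=-V$ and $H_1(C;\Z)=0$, whose
form restricts to $\Omega'$. (See also \cite{Et}.) Apply this to
$(Y,\xi_+,\Omega_+)$ and to $(-Y,\xi_-,\Omega_-)$, orienting $\xi_\pm$
by $\Omega_\pm$. We get caps $C_+$ and $C_-$, which we fix once and for
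all. The forms agree along the boundaries, so
$$
A_m=C_-\cup W_m\cup C_+
$$
is a closed symplectic manifold. It has $b^+>1$ and $b_1=0$ by (1).
Theorem~\ref{thm:adj} shows that its canonical class $K_m$ lies in
$\A(A_m)$.

Let $\Sigma\subset Z$ be a closed connected oriented surface of positive
genus. Suppose first that it lifts to the infinite cyclic cover. For
large $m$ there is a lift in the interior of $W_m$, on which $K_m$ takes
the value $c_1(L)\cdot\Sigma$. So \eqref{eqn:adj} holds for $\Sigma$ and
$c_1(L)$.

Suppose now that $\Sigma$ does not lift. Make it transverse to $Y$, put
$\Lambda=\Sigma\cap Y$, and let $\Sigma_m$ be its preimage in $W_m$.
Since $H_1(C_\pm;\Z)=0$, the link $\Lambda$ bounds a connected oriented
surface $\Sigma_\pm\subset C_\pm$, which we take of positive genus and
independent of $m$. Form the closed oriented surface
$$
\Sigma'_m=\Sigma_-\cup\Sigma_m\cup\Sigma_+\subset A_m .
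$$
Every component of the preimage of $\Sigma$ in the infinite cyclic cover
runs from one end of the cover to the other. Hence $\Sigma_m$ has no
closed component, and some component joins the two ends of $W_m$. Thus
$\Sigma'_m$ is connected, and its genus is positive.

Fix a framing of $\Lambda$ in $Y$ and a trivialisation of $L|_\Lambda$.
Euler characteristics, relative normal Euler numbers and relative Chern
numbers all add when surfaces are glued along $\Lambda$. Using (3) for
the Chern numbers, we find
\begin{align*}
\chi(\Sigma'_m)&=m\,\chi(\Sigma)+\lambda_1,\\
\Sigma'_m\cdot\Sigma'_m&=m\,\Sigma\cdot\Sigma+\lambda_2,\\
K_m\cdot\Sigma'_m&=m\,c_1(L)\cdot\Sigma+\lambda_3 .
\end{align*}
The constants $\lambda_i$ come from $\Sigma_\pm$ and do not depend on
$m$. Apply \eqref{eqn:adj} to $\Sigma'_m$ and $K_m$, divide by $m$ and
let $m\to\infty$. This gives
$-\chi(\Sigma)\geq\Sigma\cdot\Sigma+|c_1(L)\cdot\Sigma|$.
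\end{proof}

For $\epsilon=0$, let $\pi:X_K^{(p)}\to X_K$ be the cover corresponding
to the subgroup $p\Z^2\subset\Z^2$. Theorem~\ref{thm:3} is the first
part of the following

\begin{thm}
\label{thm:main}
The four classes $\pm2T\pm2g(K)F$ belong to $\A(X_K)$. If $\epsilon=0$,
their pull-backs belong to $\A(X_K^{(p)})$ for every $p\geq1$.
\end{thm}

\begin{proof}
Take $a$, $\Omega$, $\alpha$ and $\xi_\pm$ as in
proposition~\ref{prop:forms}. We apply proposition~\ref{prop:caps} to
$Z=X_K$, with $Y=Y_K$ the level $t=0$.

We begin with the line bundle. The form $\eta=\Omega+dt\wedge\alpha$ is
well defined and non-degenerate on $N_K$, though it need not be closed.
Outside $D_3$ it equals \eqref{eqn:omega}. So we can perform the
symplectic sum along $T$ exactly as we did for $\omega_a$, and we obtain
a non-degenerate $2$-form on $X_K$. Let $L$ be its canonical bundle.

The plane field $P=\ker\alpha\cap\ker dt$ is symplectic for $\eta$, and
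the quotient by it is framed by $dt,\alpha$. So $L=P^*$ away from the
$K3$ summand. The forms on $X_K$ and on $X$ agree except over $D_3$. In
$X$ the section $\partial_y$ of $P$ extends over $D_3$ without zeros. In
$X_K$ its relative Euler class is $-2g(K)F$, by
proposition~\ref{prop:forms}. With lemma~\ref{lem:basic} this gives
\begin{equation}
\label{eqn:c1}
c_1(L)=q^*K_{\omega_a}+2g(K)F=2\operatorname{sign}(a)\,T+2g(K)F .
\end{equation}

The cobordism $W_m$ is obtained from $Y_K\times[0,m]$ by summing with a
$K3$ surface along each of the $m$ lifts of $T$. The complement of a
fibre in the $K3$ surface is simply connected and has $b^+=2$, so
condition (1) holds.

Choose $\delta>0$ so small that $\alpha\wedge(\Omega+s\,d\alpha)>0$ for
$0\leq s\leq\delta$, and that $\Omega+\delta\,d\alpha$ is nowhere zero
on $\xi_+$. On $Y_K\times[0,m]$ consider the closed form
$$
\Omega+\frac{\delta}{m}\,d(t\alpha).
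$$
Its square is
$$
\frac{2\delta}{m}\,dt\wedge\alpha\wedge\Big(\Omega+\frac{\delta t}{m}\,d\alpha\Big)>0,
$$
so it is symplectic. It restricts to $\Omega_-=\Omega$ at $t=0$ and to
$\Omega_+=\Omega+\delta\,d\alpha$ at $t=m$. The two ends are identified
by a power of $f$, which preserves these forms. Near a lift of $T$, in
the coordinates pulled back from $N_K$, the form is
\begin{equation}
\label{eqn:local}
dx\wedge dy+a\,dz\wedge dx+\frac{\delta}{m}\,dt\wedge dz .
\end{equation}
Thus the lifts of $T$ are symplectic. Summing along them gives a form
$\omega_m$ on $W_m$ which satisfies (2).

The plane field $P$ is symplectic for this form too, with the same
orientation. This identifies the canonical bundle of $\omega_m$ with the
pull-back of $L$ away from the $K3$ summands. On the two ends the
identification is induced by the projections $P\to TY/\ker\Omega_\pm$,
so it is independent of $m$. Finally, varying the last coefficient in
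\eqref{eqn:local} from $\delta/m$ to $1$ gives a path of symplectic
forms ending at \eqref{eqn:omega}, along which the torus stays
symplectic with constant area. The symplectic sums along this path form
a deformation, so the identification extends over the $K3$ summands.
This proves (3).

Hence the class \eqref{eqn:c1} lies in $\A(X_K)$. Both signs of $a$ are
allowed and $\A(X_K)$ is symmetric, so we get all four classes.

Now let $\epsilon=0$. A component $Y'$ of the preimage of $Y_K$ in
$X_K^{(p)}$ is the $p$-fold cover of $Y_K$ in the direction $y$. The
corresponding cobordism $W'_m$ is a $p$-fold cover of $W_{pm}$.
Conditions (2) and (3) hold for the pulled back data. Condition (1)
holds because $W'_m$ is again a sum of a product $Y'\times[0,pm]$ with
$K3$ surfaces along tori. So proposition~\ref{prop:caps} applies to
$X_K^{(p)}$ as well.
\end{proof}

\section{Examples}
\label{sec:examples}

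We can now compare the classes of theorem~\ref{thm:main} with the basic
classes. Note first that $X_K$ and its finite covers have $b^->1$ and
contain spheres of square $-2$, coming from the $K3$ summand. With the
reversed orientation they contain tori of square $2$, obtained by adding
a handle to these spheres. By theorem~\ref{thm:adj}, any symplectic form
on them must therefore induce the given orientation.

\begin{proof}[Proof of corollary~\ref{cor:4}]
Let $\omega$ be a symplectic form on $X_K$. After a small perturbation
we may suppose that $T\cdot[\omega]$ and $F\cdot[\omega]$ are both
non-zero. By theorem~\ref{thm:taubes} and \eqref{eqn:SW},
$$
K_\omega=iT+2lF,\qquad |i|\leq2,\quad |l|\leq\deg\Delta_K\leq g(K).
$$
Lemma~\ref{lem:don} and theorem~\ref{thm:main} give
$$
2\,|T\cdot[\omega]|+2g(K)\,|F\cdot[\omega]|\ \leq\ K_\omega\cdot[\omega]
\ \leq\ |i|\,|T\cdot[\omega]|+2|l|\,|F\cdot[\omega]| .
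$$
Hence $|i|=2$ and $|l|=\deg\Delta_K=g(K)$. By \eqref{eqn:SW} the
invariant of $K_\omega$ is then, up to sign, the leading coefficient of
$\Delta_K$. It equals $\pm1$ by theorem~\ref{thm:taubes}.
\end{proof}

\begin{proof}[Proof of theorems~\ref{thm:1} and~\ref{thm:2}]
Take $\epsilon=1$ for theorem~\ref{thm:1} and $\epsilon=0$ for
theorem~\ref{thm:2}. Let $K_j$, for $j\geq1$, be the connected sum of
$j$ copies of an untwisted Whitehead double of the trefoil. It has
$\Delta_{K_j}=1$ and genus $j$. Put $X_j=X_{K_j}$. By
lemmas~\ref{lem:basic} and~\ref{lem:homeo} there is a homeomorphism
$X_j\to X$ whose lifts preserve the Seiberg-Witten invariants of all
finite covers. By corollary~\ref{cor:4}, $X_j$ is not symplectic.

Let $d_j$ be the largest divisibility of a non-zero integral class in
$\A(X_j)$. It is finite because $\A(X_j)$ is bounded. It is a
diffeomorphism invariant, since the signature is $-16$ and so every
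diffeomorphism preserves the orientation. By convexity $2jF\in\A(X_j)$,
whence $d_j\geq2j$. After passing to a subsequence, the $X_j$ are
pairwise non-diffeomorphic.

It remains to treat the finite covers when $\epsilon=0$. Each of them is
covered by some $X_j^{(p)}$, so it is enough to show that these are not
symplectic. The corresponding cover of $X$ is the sum of $T^4$ with
$E(2p^2)$ along a fibre $T'$, and $\pi^*T=p^2T'$. By
proposition~\ref{prop:product} and lemma~\ref{lem:basic}, the basic
classes of $X_j^{(p)}$ have the form $r\,\pi^*T$ with $|r|\leq2$.
Suppose that $\omega$ is a symplectic form on $X_j^{(p)}$. Since
$\pi^*F$ is not torsion, we can perturb $\omega$ so that
$\pi^*F\cdot[\omega]\neq0$. Theorems~\ref{thm:taubes}
and~\ref{thm:main} and lemma~\ref{lem:don} give
$$
2\,|\pi^*T\cdot[\omega]|+2j\,|\pi^*F\cdot[\omega]|\ \leq\ K_\omega\cdot[\omega]
\ \leq\ 2\,|\pi^*T\cdot[\omega]|,
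$$
which is a contradiction.
\end{proof}

\begin{rem}
The coefficient $2g(K)$ in theorem~\ref{thm:3} is optimal. The closed
leaf $S$ of section~\ref{sec:contact}, placed at $t=0$, has genus
$g(K)+1$ and satisfies $S\cdot S=S\cdot T=0$ and $S\cdot F=1$. So it
minimises the genus in its homology class. When $\Delta_K=1$ every basic
class of $X_K$ vanishes on this class, which in $X$ is represented by a
torus.
\end{rem}

\begin{rem}
For $\epsilon=1$ the manifold $X$ is spin, because its canonical class
is $2T$. It has $b_2=24$ and signature $-16$. By Hambleton and Teichner
\cite{HT} and Freedman's classification, the manifolds of
theorem~\ref{thm:1} are therefore homeomorphic to
$K3\,\#\,(S^2\times S^2)\,\#\,(\Sa\times S^3)$.
\end{rem}

\end{document}
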